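\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
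\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Pointwise convergence for two polynomials]{Pointwise convergence of multiple ergodic averages for two polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the averages
$$
\frac1N\sum_{n=1}^N f(T^{p(n)}x)\,g(T^{q(n)}x)
$$
converge almost everywhere for any two integer polynomials $p,q$, any invertible measure preserving transformation $T$, and any bounded functions $f,g$. This settles the Furstenberg--Bergelson--Leibman conjecture for two polynomials and one transformation. The result was known when both polynomials are linear and when their degrees differ. New cases include $\{n^2,2n^2\}$, $\{n^2,-n^2\}$ and $\{n^2,n^2+n\}$. The main step shows that the lacunary maximal function is captured, up to a small error, by a bounded number of scales that are chosen in a locally constant way.
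\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Background}
By a \emph{system} we mean a probability space $(X,\mathcal X,\mu)$ with an invertible measure preserving transformation $T$. For integer polynomials $p_1,\dots,p_k$ and bounded functions $f_1,\dots,f_k$, the averages
\begin{equation}\label{E:P}
\frac1N\sum_{n=1}^N f_1(T^{p_1(n)}x)\cdots f_k(T^{p_k(n)}x)
\end{equation}
converge in $L^2(\mu)$, by work of Host and Kra \cite{HK} and Leibman \cite{Lb}. Frantzikinakis \cite{Fr} described the limit for $k\le3$ and for the families $\{l_1p,\dots,l_kp\}$. In particular, for two essentially distinct polynomials (meaning that $p_1$, $p_2$ and $p_1-p_2$ are nonconstant) and an ergodic system, the limit depends only on the projections of the functions to the Kronecker factor $\cK$.

It is a central open problem whether these limits exist almost everywhere. This is the case of one transformation in the Furstenberg--Bergelson--Leibman conjecture; see \cite[Section 5.5]{BL} and the survey \cite{Mi}. The answer is known for one polynomial, and for polynomials of distinct degrees.

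\begin{theorem}[{\bf Bourgain \cite{B1}}]\label{T:Bourgain}
Let $p$ be an integer polynomial and $a>1$. In every system, the averages $\frac1N\sum_{n\le N}f(T^{p(n)}x)$ converge almost everywhere for $f\in L^a(\mu)$, and their maximal operator is bounded on $L^a(\mu)$.
\end{theorem}

\begin{theorem}[{\bf Kosz, Mirek, Peluse, Wan \& Wright \cite{KMPWW}}]\label{T:distinct}
If $p_1,\dots,p_k$ have distinct degrees, then the averages \eqref{E:P} converge almost everywhere for all systems and all bounded functions.
\end{theorem}

The case $\{n,p(n)\}$ of Theorem~\ref{T:distinct} was proved earlier by Krause, Mirek and Tao \cite{KMT}. Two linear polynomials are covered by Bourgain's double recurrence theorem \cite{B2}. There are further results under hypotheses on the system, for instance for $K$-systems \cite{DL}, and for the family $\{n,2n,\dots,kn\}$ in mixing systems \cite{O}.

As far as we know, no pair of essentially distinct polynomials of the same degree $d\geq2$ has been treated for general systems. Such pairs combine the difficulties of \cite{B1} and \cite{B2}. For $\{n^2,-n^2\}$ the times form a sparse set that is badly distributed in residue classes. At the same time, the modulus of the average does not change when both functions are multiplied by the same unimodular eigenfunction. So the analysis cannot be confined to a fixed set of major arcs, as it is in \cite{KMT,KMPWW}.

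\subsection{Results in ergodic theory}
We settle the problem for $k=2$.

\begin{theoremA}
Let $p,q$ be integer polynomials and let $(X,\mathcal X,\mu,T)$ be a system. If $f\in L^a(\mu)$ and $g\in L^b(\mu)$ with $1/a+1/b<1$, then the averages
\begin{equation}\label{E:two}
\frac1N\sum_{n=1}^N f(T^{p(n)}x)\,g(T^{q(n)}x)
\end{equation}
converge for almost every $x\in X$.
\end{theoremA}

What we prove is the case $\deg p=\deg q$; the rest is quoted from the two theorems above. We do not treat three or more polynomials. Combined with the limit formulas and recurrence results of \cite{Fr}, Theorem~A gives the following statements about individual orbits.

\begin{corollary*}
$(i)$ If the system is totally ergodic, $f,g$ are bounded, and $l,m$ are distinct nonzero integers, then for every nonconstant integer polynomial $p$ and almost every $x$,
$$
\lim_{N\to\infty}\frac1N\sum_{n=1}^N f(T^{lp(n)}x)g(T^{mp(n)}x)=\lim_{N\to\infty}\frac1N\sum_{n=1}^N f(T^{ln}x)g(T^{mn}x).
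$$

$(ii)$ Suppose that $p$ and $q$ have a common root modulo every positive integer. Then for every system, every $A\in\mathcal X$ and almost every $x\in A$, the density of $\{n\colon T^{p(n)}x\in A,\ T^{q(n)}x\in A\}$ exists and is positive.
\end{corollary*}

\subsection{Results on the integers}
Theorem~A follows from two finitary results. From here until the end of Section~\ref{S:scales} we assume that
\begin{equation}\label{E:standing}
p(0)=q(0)=0,\qquad \deg p=\deg q=d,\qquad d':=\deg(p-q)\ge1 .
\end{equation}
For functions on $\Z$, or on a cyclic group, we write
$$
A_N(f,g)(x)=\frac1N\sum_{n=1}^N f(x+p(n))\,g(x+q(n)).
$$
We fix $C_0$ with $|p(n)|,|q(n)|\le C_0n^d$ for $n\geq1$, and we let $W_N$ be the set of integers of absolute value at most $(C_0+1)N^d$.

The first result is a quantitative form of the fact that the Kronecker factor is characteristic.

\begin{theoremB}
Suppose that $d'=d$. There is $C=C(p,q)$ with the following property. Let $0<\delta<1/10$, $D=\exp(\log^C(1/\delta))$ and $N\ge D$. If $f,g\colon\Z\to\C$ are bounded by $1$ and $\E_{x\in[N^d]}|A_N(f,g)(x)|\ge\delta$, then
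$$
|\E_{x\in S}f(x)e(\theta x)|\ge1/D
$$
for some $\theta\in\T$ and some interval $S\subset W_N$ of length $N^d$.
\end{theoremB}

The second result is the heart of the paper. Fix $\lambda>1$, and let $\D$ be the set of integers $\lfloor\lambda^i\rfloor$ that lie in some range $[N_0,N_1]$. Let $Z$ be a power of $2$ that is large enough in terms of $N_1$, and let $f,g\colon\Z_Z\to\C$ be bounded by $1$.

\begin{definition}
A \emph{cover} is a finite set $\cC$ of pairs $(I,N)$, where $N\in\D$ and $I\subset\Z_Z$ is an interval with $|I|\ge N^d$. Its \emph{cost} is $Z^{-1}\sum_{(I,N)\in\cC}|I|$. We put
$$
M_\cC(x)=\max\{|A_N(f,g)(x)|\colon (I,N)\in\cC,\ x\in I\},
$$
where the maximum of the empty set is $0$.
\end{definition}

\begin{theoremC}
There are $C,c>0$, depending only on $p,q,\lambda$, such that for every $K\ge1$ there is a cover $\cC$ of cost at most $K$ with
$$
\E_{x\in\Z_Z}\Big(\max_{N\in\D}|A_N(f,g)(x)|-M_\cC(x)\Big)\le CK^{-c}.
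$$
\end{theoremC}

The bound does not depend on the number of scales. Since $|I|\geq N^d$, the mean of $M_\cC$ can be estimated one scale at a time, and this is how Theorem~A is deduced.

We prove Theorem~C by halving the cost of a cover repeatedly. Suppose that about $K$ scales are in use at a typical point. At each scale we may replace $f$ and $g$ by structured parts. By orthogonality, these parts typically change by about $1/K$ in mean square from one scale to the next. Averaging along a polynomial improves integrability, so a change of this size affects $A_N(f,g)$ noticeably only on a set of density $K^{-1-c}$ (Proposition~\ref{P:perturb}). These sets can be summed over all $K$ scales.

It remains to compare different scales for \emph{fixed} structured parts. When $d'=d$ there is a superpolynomial number of pairs of frequencies, and each may cease to interact at its own scale. We give every frequency a rank that takes only $\log^{O(1)}K$ values, in such a way that a pair can cease to interact only when the rank of one of its members changes (Lemma~\ref{L:pair}). When $d'<d$ the frequencies are close to rationals, and the entropy of a covariance matrix plays the role of the rank.

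Several ideas come from earlier work. Passing to local trigonometric polynomials is the starting point of \cite{B2}; see also \cite{De}. The halving argument is of Rademacher--Menshov type. Inverse theorems and improving estimates were brought into this subject in \cite{KMT}. The proof of Theorem~B lowers the step of nilsequences, as is done in \cite{Le,PSS,AS}, and it uses a commutator argument like the one in \cite[Section 4.1]{Fr}.

\medskip
{\bf Notation:} We write $[N]=\{1,\dots,N\}$, $\Z_L=\Z/L\Z$, $e(t)=e^{2\pi it}$, and $\norm{t}$ for the distance from $t$ to $\Z$. The symbol $\E$ denotes an average or a conditional expectation. Norms and inner products on $\Z_L$ refer to the uniform probability measure, and $\norm{\phi}_I=(\E_{x\in I}|\phi(x)|^2)^{1/2}$ for an interval $I$. Implied constants may depend on $p,q,\lambda$.

\section{Background on exponential sums and nilsequences}

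\subsection{Exponential sums}
We use Weyl's inequality in the following standard form; see \cite[Section 4]{GT}.

\begin{lemma}\label{L:Weyl}
Let $0<\delta<1/2$ and let $S\subset[N]$ be an arithmetic progression with $|S|\ge\delta N$. If $|\E_{n\in S}\,e(\theta_1n+\dots+\theta_dn^d)|\ge\delta$, then there is a positive integer $k\le\delta^{-O(1)}$ with $\norm{k\theta_i}\le\delta^{-O(1)}N^{-i}$ for all $i$.
\end{lemma}

For a polynomial $P$ put $B_P\phi(x)=\E_{n\in[N]}\phi(x+P(n))$. Sharper forms of the next estimates can be found in \cite{HKLMY}.

\begin{lemma}\label{L:improve}
There is an integer $\ell\ge2$ such that the following hold, with $r>2$ defined by $1/r=1/2-1/(2\ell)$. Let $P\in\{p,q,p-q,q-p\}$ have degree $k$.

$(i)$ The operator $(B_PB_P^*)^\ell$ is convolution with a kernel of size $O(N^{-k})$, supported on integers of size $O(N^k)$.

$(ii)$ If $S$ is an interval with $|S|\asymp N^k$, then $(\E_S|B_P\phi|^r)^{1/r}\ll\norm{\phi}_{S^+}$, where $S^+$ is a concentric interval of length $O(N^k)$.
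\end{lemma}
\begin{proof}
Let $m$ be the Fourier multiplier of $B_P$ on $\Z$. By Lemma~\ref{L:Weyl}, the set where $|m|\ge\delta$ has measure $\ll\delta^{-O(1)}N^{-k}$. Hence $\int_\T|m|^{2\ell}\ll N^{-k}$ for large $\ell$, which gives $(i)$. The Hausdorff--Young and H\"older inequalities now give $\norm{B_P\phi}_{\ell^r(\Z)}\ll N^{-k/(2\ell)}\norm{\phi}_{\ell^2(\Z)}$. Applying this to $\phi\mathbf 1_{S^+}$ gives $(ii)$.
\end{proof}

The next lemma says that slowly varying functions do not see the arithmetic of $p$. It holds equally for $q$.

\begin{lemma}\label{L:smooth}
There is a constant $C_1$ with the following property. Let $\Lambda\ge2$ and $N\ge\Lambda^{10C_1}$. Let $h\colon\Z_L\to\C$ be bounded by $\Lambda$ and constant on the parts of a partition into intervals of length at least $N$. Put $h^\flat(x)=\E_{1\le m\le N^d/\Lambda^{C_1}}h(x+m)$. If $w\colon\Z\to\C$ is bounded by $1$ and has period $k\le\Lambda$, then
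$$
\big\Vert\E_{n\in[N]}w(n)h(\cdot+p(n))-(\E_{n\in[k]}w(n))\,B_ph^\flat\big\Vert_2\ll\Lambda^{-1}.
$$
\end{lemma}
\begin{proof}
We have $\norm{h(\cdot+1)-h}_2\le2\Lambda N^{-1/2}$. So the part of $h$ with frequencies $\norm\xi>N^{-1/4}$ has norm $O(\Lambda N^{-1/4})$. Suppose that $\norm\xi\le N^{-1/4}$ and $|\E_{n\in[N]}w(n)e(\xi p(n))|\ge\Lambda^{-2}$. Lemma~\ref{L:Weyl}, applied on a residue class modulo $k$, gives $\norm{k'\xi}\le\Lambda^{O(1)}N^{-d}$ with $k'\le\Lambda^{O(1)}$. For large $C_1$ this forces $\norm\xi\le\Lambda^{O(1)}N^{-d}$, and the multiplier of $h\mapsto h^\flat$ at $\xi$ is then $1+O(\Lambda^{-2})$. Thus we may replace $h$ by $h^\flat$ in the first average, with an error $O(\Lambda^{-1})$. Finally, the increments of $n\mapsto h^\flat(x+p(n))$ are $O(\Lambda^{C_1+1}/N)$, so we may replace $w$ by its mean.
\end{proof}

\subsection{Nilsequences}\label{SS:nil}
We follow the terminology of \cite{GT,LSS}. Let $0<\delta<1/10$. A quantity is \emph{controlled} if it is at most $\exp(\log^{O(1)}(1/\delta))$, and \emph{substantial} if its reciprocal is controlled in absolute value. Whatever is controlled with respect to a substantial $\delta'$ is controlled with respect to $\delta$. In this subsection $N$ exceeds a sufficiently large controlled quantity.

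A real polynomial $\sum\alpha_{ij}x^in^j$ is \emph{smooth} if there is a controlled $k\in\N$ such that $N^{di+j}\norm{k\alpha_{ij}}$ is controlled for all $(i,j)\ne(0,0)$. This includes polynomials in only one of the two variables.

A \emph{controlled nilsequence} is a sequence $F(a(\cdot)\Gamma)$ of the following kind. The group $G$ is a connected, simply connected nilpotent Lie group of dimension $\log^{O(1)}(1/\delta)$, with a filtration of degree $O(1)$, and $a$ is a polynomial sequence in $G$. The complexity of $G/\Gamma$ and the Lipschitz norm of $F$ are controlled, and $|F|\le1$. The \emph{step} is the nilpotency class of $G$, and $G_s$ denotes the $s$-th term of the lower central series.

Such a sequence is an \emph{$s$-character} if its step is at most $s$ and $F(zy)=e(\chi(z))F(y)$ for $z\in G_s$, where $\chi$ has controlled height. It is \emph{reducible} if there are at most $\dim G$ horizontal characters $\eta\colon G\to\R$ of controlled height such that each $\eta\circ a$ is smooth, and $\chi$ vanishes on all $s$-fold commutators of elements of their common kernel. We need four facts.

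\smallskip
(N1) (Leng, Sah and Sawhney \cite{LSS}.) If $|f|\le1$, $s=O(1)$, and the Gowers norm $\norm f_{U^{s+1}(W_N)}$ is substantial, then $f$ has substantial correlation on $W_N$ with a controlled nilsequence of step at most $s$.

\smallskip
(N2) (Fourier expansion along $G_s$.) Up to any prescribed substantial uniform error, a controlled nilsequence of step at most $s$ is a sum of a controlled number of $s$-characters.

\smallskip
(N3) (Leng \cite{Le}.) An $s$-character in the variables $(x,n)$ whose mean over $[N^d]\times[N]$ is substantial is reducible. In particular, if the mean of $e(P(x,n))$ is substantial for a polynomial $P$ of bounded degree, then $P$ is smooth.

\smallskip
(N4) (Factorization; see \cite{Le,LSS}.) Let $s\ge2$ and let $\psi$ be a reducible $s$-character in the variable $x$. Then $W_N$ splits into a controlled number of progressions, on each of which $\psi$ agrees with a controlled nilsequence of step at most $s-1$, up to any prescribed substantial error.\footnote{One factors $a$ as a product of a slowly varying sequence, a sequence in the common kernel $G'$, and a rational sequence, and one freezes the outer factors on progressions. Since $\chi$ vanishes on $G'_s$, the resulting function descends to $G'/G'_s$.}

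\subsection{Two inverse theorems}
Put $p_0=0$, $p_1=p$, $p_2=q$, and for functions on $\Z$ bounded by $1$ let
$$
\cL(f_0,f_1,f_2)=\E_{x\in[N^d]}\E_{n\in[N]}\prod_{j=0}^2f_j(x+p_j(n)).
$$
In the next two statements $0<\delta<1/10$ and $N\ge\delta^{-C}$ for a large constant $C$.

\begin{theorem}[{\bf Kravitz, Kuca \& Leng \cite{KKL}}]\label{T:KKL}
Suppose that $d'=d$. There is $s_0=O(1)$ such that $|\cL(f_0,f_1,f_2)|\ge\delta$ implies $\norm{f_j}_{U^{s_0+1}(W_N)}\ge\delta^{O(1)}$ for $j=0,1,2$.
\end{theorem}

This is the one-dimensional case of the box norm estimate of \cite{KKL}. Since every $p_i-p_j$ has degree $d$, each box is a progression of bounded step and of length comparable to $N^d$, so the box norm is controlled by a Gowers norm.

\begin{theorem}[{\bf Peluse \cite{Pe}}]\label{T:Peluse}
Suppose that $d'<d$ and $|\cL(f_0,f_1,f_2)|\ge\delta$. Then there are positive integers $k\le\delta^{-O(1)}$ and $N'$, with $\delta^{O(1)}N^{d'}\le N'\le N^{d'}$, such that
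$$
\E_{x\in W_N}|\E_{j\in[N']}f_1(x+kj)|\ge\delta^{O(1)}.
$$
\end{theorem}

This is the inverse theorem for polynomials of distinct degrees, as stated in \cite[Section 6]{KMT}, applied to the pattern $y$, $y+p(n)-q(n)$, $y-q(n)$.

\section{Estimates at a single scale}

\subsection{Proof of Theorem B}
For $s\ge1$ let $(\mathrm R_s)$ be the following statement. If $f_0,f_1,f_2$ are bounded by $1$ and $\cL(f_0,f_1,f_2)$ is substantial, then it remains substantial after any one prescribed $f_j$ is replaced by a suitable controlled nilsequence of step at most $s$. Let $(\mathrm R_0)$ be the same statement with a linear phase $e(\theta x)$ in place of the nilsequence.

It suffices to prove $(\mathrm R_0)$. Indeed, $|\cL(f_0,f,g)|\ge\delta$ for some $f_0$. After replacing $f_0$ and $g$ by linear phases and fixing a suitable $n$, we get the conclusion with $S=p(n)+[N^d]$.

{\bf The statement $(\mathrm R_{s_0})$.} Write $\cL(f_0,f_1,f_2)=N^{-d}\sum_{y\in W_N}f_j(y)\Delta(y)$, where $|\Delta|\le1$ and $\Delta$ depends only on the other two functions. By Cauchy--Schwarz, $\cL$ remains substantial when $f_j$ is replaced by $\overline\Delta$. Now apply Theorem~\ref{T:KKL} and (N1) to $\Delta$.

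{\bf From $(\mathrm R_s)$ to $(\mathrm R_{s-1})$ for $s\ge2$.} By $(\mathrm R_s)$ and (N2) we can replace $f_j$ by an $s$-character $\psi_j$. We claim that $\psi_j$ is reducible. Granting this, (N4) lets us replace $\psi_j$ by $\mathbf 1_S\psi'$, where $S$ is a progression and $\psi'$ has step at most $s-1$. The function $\mathbf 1_S$ is within $\varepsilon$ in $L^1(W_N)$ of a trigonometric polynomial whose coefficients have absolute sum $\varepsilon^{-O(1)}$. So we can replace $\mathbf 1_S$ by a linear phase, and $(\mathrm R_{s-1})$ follows.

To prove the claim, replace the other two functions by $s$-characters as well. Write $\psi_i=F_i(a_i(\cdot)\Gamma_i)$,on a group $G^{(i)}$ and with vertical frequency $\chi_i$. Apply (N3) to $\prod_i\psi_i(x+p_i(n))$ on $G^{(0)}\times G^{(1)}\times G^{(2)}$. Let $V$ be the rational span of the resulting horizontal characters $\eta=(\eta_0,\eta_1,\eta_2)$.

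For $i\ne j$, let $V_i$ consist of the elements of $V$ that involve only the coordinates $i$ and $j$. By Cramer's rule, $V_i$ has a basis of integer combinations of the original characters with controlled coefficients. For $\eta$ in this basis, put $P_i=\eta_i\circ a_i$ and $P_j=\eta_j\circ a_j$. Then $P_i(x+p_i(n))+P_j(x+p_j(n))$ is smooth. Substituting $x=-p_i(n)$, we see that $P_j(p_j(n)-p_i(n))$ is smooth in $n$. Since $p_j-p_i$ has degree $d$, the leading term of $P_j(x)$ is smooth. Subtracting it and repeating, we find that $P_j(x)$ is smooth.

Let $G'\subset G^{(j)}$ be the common kernel of the characters $\eta_j$ obtained in this way, for both values of $i$. Let $G''$ be the common kernel of $V$. By linear duality in the abelianization, the projection of $G''$ to the coordinates $i,j$ is the common kernel of $V_i$. So for each $i\ne j$, every $v\in G'$ is the $j$-th coordinate of an element of $G''$ whose $i$-th coordinate is trivial.

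Given $v_1,\dots,v_s\in G'$, lift them to $G''$, using one value of $i$ for $v_1$ and the other for $v_2$. The commutator of the lifts equals $[\dots[v_1,v_2],\dots,v_s]$ in coordinate $j$, and it is trivial in the other two coordinates. It is annihilated by $(\chi_0,\chi_1,\chi_2)$. So $\chi_j$ vanishes on $s$-fold commutators in $G'$, which proves the claim.

{\bf From $(\mathrm R_1)$ to $(\mathrm R_0)$.} By $(\mathrm R_1)$ and (N2), we can replace $f_j$ by a polynomial phase $e(P_j)$. If we do the same for the other two functions, then (N3) shows that $\sum_iP_i(x+p_i(n))$ is smooth. Suppose that the $P_i$ have degree at most $m\ge2$. Let $\alpha_i$ be the coefficient of $x^m$ in $P_i$, and let $c_i$ be the coefficient of $n^d$ in $p_i$. For $l=0,1,2$, the coefficient of $x^{m-l}n^{dl}$ in the sum is $\binom ml\sum_i\alpha_ic_i^l$. The $c_i$ are distinct, so each $\alpha_ix^m$ is smooth.

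Subtracting these terms and repeating, we see that $P_j$ is the sum of a linear polynomial and a smooth one. Hence $W_N$ splits into a controlled number of progressions on which $e(P_j)$ is close to a constant multiple of a linear phase. We remove the indicator of the progression as before. \qed

\subsection{An inverse theorem for unbounded functions}
Fourier truncations of bounded functions need not be bounded, so we need a version of these theorems in $L^2$. From now on $K$ is a large parameter, and $o(1)$ refers to $K\to\infty$.

\begin{definition}
If $d'=d$, a \emph{test function} (of any order) is a character of $\Z_L$. If $d'<d$, a \emph{test function of order $D$} is a function $u$ on $\Z_L$ with $|u|\le1$ and $|u(\cdot+k)-u|\le DN^{-d'}$ for some positive integer $k\le D$.
\end{definition}

\begin{proposition}\label{P:L2}
There is $D=\exp(\log^{O(1)}K)\ge K^{10}$ with the following property. Let $N\ge D$, $N^d\le L\le KN^d$, and $\phi\colon\Z_L\to\C$. Suppose that $\norm\phi_S\le K$ for all intervals $S$ of length $N^{d'}$, and that $|\langle\phi,u\rangle|\le1/D$ for all test functions $u$ of order $D$. Then
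$$
\norm{A_N(\phi,\psi)}_1\le K^{-10}\quad\text{and}\quad\norm{A_N(\psi,\phi)}_1\le K^{-10}\qquad\text{whenever }\norm\psi_2\le K.
$$
\end{proposition}
\begin{proof}
We use the terminology of Section~\ref{SS:nil} with $\delta=1/K$. By symmetry we may suppose that the first conclusion fails. For $|h|\le1$ put
$$
U\psi(y)=\E_{n\in[N]}h(y-p(n))\,\psi(y+q(n)-p(n)).
$$
For a suitable $h$ we have $\langle U\psi,\overline\phi\rangle>K^{-10}$, and so $\norm{U^*\overline\phi}_2>K^{-11}$. Note that $U$ is a contraction, and that $U^*$ has the same form with $p$ and $q$ exchanged.

Let $\phi_1=(UU^*)^\ell\overline\phi$ and $\psi_1=U^*\phi_1$. By Lemma~\ref{L:improve}$(i)$, both functions are $O(K)$ pointwise. Jensen's inequality for the spectral measure of $UU^*$ gives
$$
\langle U\psi_1,\phi_1\rangle=\langle(UU^*)^{2\ell+1}\overline\phi,\overline\phi\rangle\ge K^{-O(1)}.
$$
So $|A_N(\overline{\phi_1},\psi_1)|$ has mean at least $K^{-O(1)}$ on some interval of length $N^d$.

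We deduce that $\phi_1$ has substantial correlation with a test function $u$ of controlled order. If $d'=d$, apply Theorem~B, smooth the function $\mathbf 1_Se(\theta\,\cdot)$, and expand it in characters of $\Z_L$. If $d'<d$, apply Theorem~\ref{T:Peluse} and take $u=\E_{j\in[N']}u_0(\cdot-kj)$ for a suitable $u_0$ with $|u_0|\le1$. Thus $\langle\overline\phi,(UU^*)^\ell u\rangle$ is substantial.

We claim that if $u$ is a test function of controlled order, then $Uu$ and $U^*u$ can be approximated in $L^2$, to any substantial accuracy $\varepsilon$, by linear combinations of test functions of controlled order whose coefficients have controlled absolute sum. Applying the claim $2\ell$ times, we find that $\phi$ has substantial correlation with a test function of controlled order. This is a contradiction if $D$ is large enough.

Suppose that $d'=d$ and $u=e(\zeta\,\cdot)$. Then $Uu=u\,h'$, where $h'$ is obtained from $h$ by the Fourier multiplier $\xi\mapsto\E_ne(-\xi p(n)+\zeta(q-p)(n))$. By Lemma~\ref{L:Weyl}, this multiplier exceeds $\varepsilon$ at no more than $\varepsilon^{-O(1)}K$ frequencies. We discard the others.

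Suppose that $d'<d$. We can split $[N]$ into progressions of step $k$ and of substantial density, on each of which $u(y+q(n)-p(n))$ varies by at most $\varepsilon$ for every $y$. So $Uu$ is within $\varepsilon$ of an average of functions $u(y+y_0)\,\E_{n\in S}h(y-p(n))$, where $S$ is one of these progressions. In the second factor we again keep only the frequencies $\xi$ at which the multiplier exceeds $\varepsilon$. By Lemma~\ref{L:Weyl} their number is controlled, and for each of them $N^d\norm{k'\xi}$ is controlled for some controlled $k'$. Hence $u(y+y_0)e(\xi y)$ is a test function of controlled order, with step $kk'$.
\end{proof}

\subsection{Perturbing the structured parts}
We now fix the parameters for the rest of the proof. With $D$ as in Proposition~\ref{P:L2} and a small constant $\kappa>0$, put
$$
H=\lceil K^{2\kappa}\rceil,\qquad \Lambda=D^{100},\qquad \Theta=\exp(\log^3\Lambda).
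$$
Note that $\log\Theta=K^{o(1)}$. A quantity is \emph{negligible} if it is $O(K^{-10})$.

If $|f|\le1$ on $\Z_L$, we call $f_*$ a \emph{structured part} of $f$ at scale $N$ if $\norm{f_*}_2\le2$, $|f_*|\le D^7$, and $\phi=f-f_*$ satisfies the hypotheses of Proposition~\ref{P:L2}.

\begin{proposition}\label{P:perturb}
The following holds if $\kappa$ is small enough and $K$ is large enough. Let $N\ge\Theta$, and let $L$ be a power of $2$ with $N^d\le L\ll HN^d$. Let $f,g\colon\Z_L\to\C$ be bounded by $1$, with structured parts $f_*,g_*$. Suppose that $|F|,|G|\le D^7$ and
$$
\norm{f_*-F}_2^2+\norm{g_*-G}_2^2\le\tau:=K^{-1+8\kappa}.
$$
Then $|A_N(f,g)-A_N(F,G)|\le K^{-\kappa}$ outside a set of density at most $K^{-1-2\kappa}$.
\end{proposition}
\begin{proof}
Put $\phi=f_*-F$ and $\psi=g_*-G$. By two applications of Proposition~\ref{P:L2}, the function $A_N(F,G)-A_N(f-\phi,g-\psi)$ has negligible $L^1$ norm. It therefore suffices to estimate
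$$
B_p|\phi|+B_q|\psi|+A_N(|\phi|,|\psi|).
$$
By Lemma~\ref{L:improve}$(ii)$, the first two terms have $L^r$ norm $O((H\tau)^{1/2})$. So they exceed $K^{-\kappa}/10$ on a set of density $O(K^{-r/2+6r\kappa})$. This is acceptable for small $\kappa$, because $r>2$.

For the third term, partition $\Z_L$ into equal intervals $S$ of length between $N^{d'}$ and $2N^{d'}$. Let $\tilde\phi$ be the function equal to $\norm\phi_S$ on each $S$. Put $Y=K^{1/(12d)}$ and $\phi'=|\phi|\mathbf 1_{\{|\phi|>Y\tilde\phi\}}$. Define $\tilde\psi,\psi'$ in the same way. Then
\begin{equation}\label{E:three}
A_N(|\phi|,|\psi|)\le A_N(\phi',|\psi|)+A_N(|\phi|,\psi')+Y^2\big(B_p(\tilde\phi^2)+B_q(\tilde\psi^2)\big).
\end{equation}
If $r'$ is the exponent dual to $r$, then $(\E_S|\phi'|^{r'})^{1/r'}\le Y^{-1/\ell}\norm\phi_S$. Applying H\"older's inequality and Lemma~\ref{L:improve}$(ii)$ on each $S$, and then Cauchy--Schwarz, we get
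$$
\norm{A_N(\phi',|\psi|)}_1=\langle\phi',B_{q-p}|\psi|\rangle\ll Y^{-1/\ell}\tau.
$$
The second term in \eqref{E:three} obeys the same bound.

Next let $h=\tilde\phi^2$, so that $\norm h_1\le\tau$. By Lemma~\ref{L:smooth} we may replace $B_ph$ by $B_ph^\flat$. The terms $n\le N/Y^3$ contribute at most $\tau/Y^3$ to its $L^1$ norm. For larger $n$ the values $p(n)$ are separated by $\gg(N/Y^3)^{d-1}$. So the remaining terms form a convolution of $h$ with a kernel of size $O(Y^{3d}N^{-d})$, and they contribute $O(Y^{3d}H\tau)$ at every point. The same applies to $B_q(\tilde\psi^2)$.

Altogether, $A_N(|\phi|,|\psi|)$ is at most $O(Y^{3d+2}H\tau)\le K^{-1/2}$ plus a function of $L^1$ norm $O(Y^{-1/\ell}\tau)$. The latter exceeds $K^{-\kappa}/10$ on a set of density $O(K^{-1+9\kappa-1/(12d\ell)})$, which is acceptable for small $\kappa$.
\end{proof}

\section{Reducing the number of scales}\label{S:scales}

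In this section we prove Theorem~C. It is a consequence of the following statement.

\begin{proposition}\label{P:halve}
If $K$ is large enough and $\cC$ is a cover of cost at most $K$, then there is a cover $\cC'$ of cost at most $K/2$ with $\E(M_\cC-M_{\cC'})_+\le K^{-\kappa/2}$.
\end{proposition}

Indeed, we may assume in Theorem~C that $K$ is large. The cover $\{(\Z_Z,N)\colon N\in\D\}$ has cost at most $2^jK$ for some $j$. We apply the proposition with the parameters $2^jK,\dots,2K$ in turn, and sum the errors.

\subsection{Some preparatory work}\label{SS:chain}
If an interval $I$ is paired with a scale $N$, let $I^\circ$ be the set of its points at distance more than $C_0N^d$ from its endpoints. At these points $A_N$ can be computed in $I$, regarded as a cyclic group.

Cutting up the intervals of $\cC$, we may assume that $|I|\le2N^d$ for $(I,N)\in\cC$. Let $L(N)$ be the least power of $2$ exceeding $20(C_0+1)N^d$. Consider the dyadic grid on $\Z_Z$ and its translate by $\lfloor Z/3\rfloor$. The endpoints of the intervals of length $L$ in the two grids are at least $L/3-1$ apart. So for each $(I,N)\in\cC$, one of the grids has an interval $\tilde I$ of length $L(N)$ with $I\subset\tilde I^\circ$.

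We put the pairs $(\Z_Z,N)$ with $N\in\D$ and $N<\Theta$ into $\cC'$, at a cost $O(\log\Theta)$. We split the pairs of $\cC$ with $N\geq\Theta$ into $O(\log\Theta)$ classes, so that each class uses one grid, and any two of its scales differ by a factor of at least $\Theta^3$. Since $\log\Theta=K^{o(1)}$, it suffices to treat one class $\cC$, and to find $\cC'$ with
\begin{equation}\label{E:goal}
\operatorname{cost}(\cC')\le K^{1-\kappa+o(1)},\qquad \E(M_\cC-M_{\cC'})_+\ll K^{-\kappa}.
\end{equation}
After a translation, the grid is the standard one on $[0,Z)$.

Each scale $N$ of the class defines a \emph{level}, which consists of the dyadic intervals of length $L(N)$. Between any two consecutive scales we insert a scale $N'\in\D$ that differs from both by a factor of at least $\Theta$. Its level consists of the dyadic intervals of some fixed length comparable to $HN'^d$. Lengths on consecutive levels differ by a factor of at least $\Theta^{1/2}$. We write $N_I$ for the scale of the level of $I$. The level with the shortest intervals is the \emph{bottom}.

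Call the intervals $\tilde I$ \emph{marked}, and put $R=H\lceil K^{1-\kappa}\rceil$. The marked intervals have total length $O(KZ)$. So the points that lie in more than $R$ of them have density $O(K^{-\kappa})$, and they can be ignored.

For $1\le i\le R$, assign to each point the $i$-th longest marked interval containing it, or its bottom interval if there is none. This defines a partition $\cQ_{2i-1}$ of $[0,Z)$. Let $\cQ_{2i}$ be obtained from it by subdividing each interval that is not at the bottom into intervals of the next level. Each partition in the \emph{chain} $\cQ_1,\dots,\cQ_{2R}$ refines the previous one.

We divide the chain into $R/H$ \emph{blocks} of $2H$ consecutive partitions. Let $I$ belong to a partition that is not the first of its block. We then write
$$
J\supseteq J'\supseteq I
$$
for the intervals of the first and second partitions of that block that contain $I$. We call $I$ \emph{active} if it is not at the bottom. An active interval belongs to exactly one partition of the chain, and its $J'$ is an active interval on an inserted level.

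\begin{proposition}\label{P:model}
There are functions $\Psi_{J'}$, and a family $\cB$ of active intervals of total length at most $K^{1-\kappa+o(1)}Z$, with the following properties. If $I$ is active and $I\notin\cB$, then $J'\notin\cB$, and
$$
|A_{N_I}(f,g)-\Psi_{J'}|\le2K^{-\kappa}
$$
at all but $2K^{-1-2\kappa}|I|$ points of $I^\circ$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{P:halve}, assuming Proposition~\ref{P:model}]
Let $\cC'$ consist of the pairs $(I,N_I)$ for the following intervals $I$: the bottom intervals, the intervals of the first two partitions of each block, the intervals in $\cB$, and the active $I\ne J'$ that are not contained in $(J')^\circ$. Intervals of the last kind have total length $O(Z/H)$ in each partition. So $\cC'$ has cost at most $O(R/H)+K^{1-\kappa+o(1)}$.

Every other interval $I$ of the chain is active, lies in $(J')^\circ$, and satisfies $I,J'\notin\cB$. Hence, on $I^\circ$,
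$$
|A_{N_I}(f,g)|\le|A_{N_{J'}}(f,g)|+4K^{-\kappa}\le M_{\cC'}+4K^{-\kappa},
$$
except at the exceptional points of $I$ and $J'$. All the exceptional points together have density at most $4RK^{-1-2\kappa}\ll K^{-\kappa}$. This proves \eqref{E:goal}.
\end{proof}

We prove Proposition~\ref{P:model} separately for $d'=d$ and $d'<d$.

\subsection{Different leading coefficients}
Assume that $d'=d$. Let $\bp,\bq\in\Z^d$ be the coefficient vectors of $p,q$. For $\theta\in\T^d$ put $m_N(\theta)=\E_{n\in[N]}e(\theta_1n+\dots+\theta_dn^d)$. Then
\begin{equation}\label{E:symbol}
A_N\big(e(\xi\,\cdot),e(\zeta\,\cdot)\big)(x)=m_N(\xi\bp+\zeta\bq)\,e((\xi+\zeta)x).
\end{equation}
Let $\fM(N)$ be the set of $\theta$ such that $\norm{\theta_i-a_i/k}\le QN^{-i}$ for all $i$, for some $k\le Q$ and $a\in\Z^d$. By Lemma~\ref{L:Weyl} we can choose $Q=\Lambda^{O(1)}\ge\Lambda^3$ so that $|m_N|\le\Lambda^{-5}$ outside $\fM(N)$. The sets $\fM(N)$ are symmetric, contain $0$, and decrease with $N$. We write $\rho\fM(N)$ for the $\rho$-fold sumset.

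\subsubsection{{\bf Clusters}}
Expand $f$ and $g$ in Fourier series on each interval of the chain. For such an interval $I$, let $\Xi_I\subset\T$ be the set of frequencies at which $f$ or $g$ has a coefficient of size at least $1/D$, on $I$ or on an interval of the chain containing $I$. Then $|\Xi_I|\le4RD^2\le D^3$.

The \emph{clusters} of $I$ are the connected components of the closed $\Lambda/|I|$-neighborhood of $\Xi_I$. For a cluster $\omega$, let $P_{I,\omega}$ be the orthogonal projection of $L^2(I)$ onto the frequencies in $\omega\cap|I|^{-1}\Z$. The functions $f_I=\sum_\omega P_{I,\omega}f$ and $g_I=\sum_\omega P_{I,\omega}g$ have at most $\Lambda^2$ frequencies each. The usual bound for the Dirichlet kernel gives $|P_{I,\omega}f|\ll\log\Lambda$. So $f_I$ and $g_I$ are structured parts of $f$ and $g$ on $I$.

Suppose that $I\subseteq J'\subsetneq J$. Each cluster $\omega$ of $J$ lies in a cluster $\omega^I$ of $I$. Put $F_\omega=P_{J,\omega}f$ and $G_\omega=P_{J,\omega}g$, regarded as trigonometric polynomials on $\Z$. We claim that
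\begin{equation}\label{E:nested}
\norm{F_\omega-P_{I,\omega^I}F_\omega}_I\le D^{-40},\qquad
\big|\norm{F_\omega}_I-\norm{F_\omega}_{J'}\big|\le D^{-40},
\end{equation}
and likewise for $G_\omega$. To see this, pick $\xi\in\Xi_J\cap\omega$. The function $F_\omega(x)e(-\xi x)$ varies by $O(\Lambda^4|J'|/|J|)\le\Lambda^{-1}$ on $J'$. Moreover, $\omega^I$ contains the $\Lambda/|I|$-neighborhood of $\xi$, so $e(\xi x)$ is within $O(\Lambda^{-1/2})$ of the range of $P_{I,\omega^I}$. This proves \eqref{E:nested}. There are at most $D^3$ clusters, so the errors in \eqref{E:nested} remain negligible in all the sums below.

\subsubsection{{\bf Ranks}}
Put $U_I=\Xi_I\bp\cup(-\Xi_I\bq)\subset\T^d$ and $\rho_0=2\lceil10\log_2D\rceil$. For a cluster $\omega$ of $I$ and $0\le\rho\le\rho_0$, let
$$
n_\rho(\omega)=\big|U_I\cap(\omega\bp+\rho\fM(N_I))\big|\ge1 .
$$
The \emph{$f$-rank} of $\omega$ is the pair
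$$
\Big(\lfloor\log_2|\Xi_I\cap\omega|\rfloor,\ \sum_{\rho=0}^{\rho_0}\lfloor2\log_2n_\rho(\omega)\rfloor\Big).
$$
We define $n'_\rho(\omega)$ and the \emph{$g$-rank} in the same way, with $-\omega\bq$ in place of $\omega\bp$. Ranks are ordered lexicographically. They take $O(\log^3D)=K^{o(1)}$ values.

None of the counts in this definition can decrease when we pass from a cluster $\omega$ of $J$ to $\omega^I$. We say that $\omega$ is \emph{$f$-stable at $I$} if $\omega$ and $\omega^I$ have the same $f$-rank, and we define $g$-stability similarly. Three properties follow from the definition, and they hold for $g$ as well.

$(a)$ If $\omega$ is $f$-stable at $I$, then it is $f$-stable at $J'$.

$(b)$ Distinct clusters of $J$ that have the same $f$-rank and are $f$-stable at $I$ lie in distinct clusters of $I$.

$(c)$ If $\omega$ is $f$-stable at $I$, then $n_\rho(\omega^I)\le\sqrt2\,n_\rho(\omega)$ for all $\rho\le\rho_0$.

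\begin{lemma}\label{L:pair}
Let $\omega$ be $f$-stable and $\omega'$ be $g$-stable at $I$, and let $\xi\in\omega$ and $\zeta\in\omega'$. Then $m_N(\xi\bp+\zeta\bq)$ varies by $O(\Lambda^{-5})$ over the range $N_I\le N\le N_{J'}$.
\end{lemma}
\begin{proof}
Put $\theta=\xi\bp+\zeta\bq$. If $\theta\notin\fM(N_I)$, then $|m_N(\theta)|\le\Lambda^{-5}$ throughout the range. So assume that $\theta\in\fM(N_I)$. We claim that
\begin{equation}\label{E:persist}
\theta\in(2\rho_0+2)\fM(N_J).
\end{equation}
Suppose that this fails. Both $(\omega-\omega)\bp$ and $(\omega'-\omega')\bq$ lie in $\fM(N_J)$. So for $\rho\le\rho_0$ the sets
$$
\omega\bp+\rho\fM(N_J)\qquad\text{and}\qquad-\omega'\bq+\rho\fM(N_J)
$$
are disjoint. Since $\theta\in\fM(N_I)$, their union lies in $\xi\bp+(\rho+2)\fM(N_I)$, and also in $-\zeta\bq+(\rho+2)\fM(N_I)$. By $(c)$, for $\rho\le\rho_0-2$, each of $n_{\rho+2}(\omega)$ and $n'_{\rho+2}(\omega')$ is at least $(n_\rho(\omega)+n'_\rho(\omega'))/\sqrt2$. Thus $n_\rho(\omega)+n'_\rho(\omega')$ grows by a factor $\sqrt2$ whenever $\rho$ increases by $2$. At $\rho=\rho_0$ it exceeds $D^5>|U_J|$, which is absurd.

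By \eqref{E:persist}, we have $\theta=a/k+\beta$ with $k\le Q^{2\rho_0+2}\le\Theta^{1/2}$ and $|\beta_i|\le(2\rho_0+2)QN_J^{-i}$. Our range satisfies $\Theta\le N\le N_J/\Theta$. Therefore $m_N(\theta)=m_k(a/k)+O(\Theta^{-1/2})$.
\end{proof}

\subsubsection{{\bf Energy}}
Let $P_I^t$ and $P_I^{\ge t}$ be the sums of the projections $P_{I,\omega}$ over the clusters of $f$-rank equal to $t$ and at least $t$, respectively. Put
$$
\cE_f(I)=\sum_t\norm{P_I^tf-P_J^tf}_I^2,\qquad
\cU_f(I)=\sum_{\omega\text{ not $f$-stable at }I}\norm{F_\omega}_I^2 .
$$
Both vanish if $I=J$. Define $\cE_g,\cU_g$ in the same way using $g$-ranks, and let $\cE=\cE_f+\cU_f+\cE_g+\cU_g$.

\begin{lemma}\label{L:energy}
We have $\sum_{i=1}^{2R}\sum_{I\in\cQ_i}|I|\,\cE(I)\le K^{2\kappa+o(1)}Z$.
\end{lemma}
\begin{proof}
We treat $f$. Ranks do not decrease, so by \eqref{E:nested} the restriction of $P_J^{\ge t}f$ to $I$ is at negligible distance from the range of $P_I^{\ge t}$. Hence, up to a negligible error,
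$$
\norm{P_I^{\ge t}f-P_J^{\ge t}f}_I^2=\norm{f-P_J^{\ge t}f}_I^2-\norm{f-P_I^{\ge t}f}_I^2 .
$$
This argument applies to any two nested intervals of the chain. So the numbers
$$
e_t(\cQ)=Z^{-1}\sum_{I\in\cQ}|I|\,\norm{f-P_I^{\ge t}f}_I^2\in[0,1]
$$
decrease along the chain, up to negligible errors. Moreover, for each partition, the average of $\norm{P_I^{\ge t}f-P_J^{\ge t}f}_I^2$ is at most the decrease of $e_t$ over its block, again up to a negligible error. The sum of these averages over the chain is therefore $O(H)$. Since $P_I^t$ is a difference of two projections of the form $P_I^{\ge t}$, we get the required bound for $\cE_f$.

For $\cU_f$, fix $J$ and $t$, and let $F=P_J^tf$. By \eqref{E:nested}, the function $P_I^tF$ agrees, up to a negligible error, with the sum of the $F_\omega$ over the clusters of rank $t$ that are stable at $I$. By $(b)$ these terms are orthogonal on $I$, up to negligible errors. So the clusters of rank $t$ contribute
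$$
\sum_{\omega\text{ of rank }t}\norm{F_\omega}_I^2-\norm{P_I^tF}_I^2
$$
to $\cU_f(I)$, up to a negligible error. Now average over the intervals $I\subset J$ of one partition, with weights $|I|/|J|$. The $F_\omega$ are orthogonal on $J$, so the first term has the same average as $\norm F_I^2$. It remains to note that
$$
\norm F_I^2-\norm{P_I^tF}_I^2=\norm{F-P_I^tF}_I^2\le\norm{F-P_I^tf}_I^2 .
$$
Thus, on each partition, the average of $\cU_f$ exceeds that of $\cE_f$ by at most $K^{-9}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:model} when $d'=d$]
Call an active interval $I$ \emph{light} if $\cE(I)\le K^{-1+5\kappa}$. Put $I$ into $\cB$ if $I$ or $J'$ is not light. By Lemma~\ref{L:energy}, these intervals have total length at most $2H\cdot K^{1-3\kappa+o(1)}Z$, which is acceptable.

Fix a light $J'$, and let $I_0\subseteq J'$ be a shortest light interval of its block. Let $F$ be the sum of the $F_\omega$ over the clusters of $J$ that are $f$-stable at $I_0$. Let $G$ be the sum of the $G_\omega$ over those that are $g$-stable at $I_0$. Put $\Psi_{J'}=A_{N_{J'}}(F,G)$. By \eqref{E:symbol} and Lemma~\ref{L:pair}, for every light $I\subseteq J'$ of the block we have
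\begin{equation}\label{E:frozen}
A_{N_I}(F,G)=\Psi_{J'}+O(\Lambda^{-1})\qquad\text{at every point.}
\end{equation}

Next we estimate $f_J-F$ on $J'$. Its clusters of a given rank $t$ are of two kinds. Those that are not stable at $J'$ add up to $(1-P^t_{J'})P_J^tf$, up to a negligible error, and this function has norm at most $\norm{P_J^tf-P^t_{J'}f}_{J'}$. The others are stable at $J'$ but not at $I_0$. By $(b)$ and \eqref{E:nested}, they are almost orthogonal on $J'$, and they have almost the same norms on $J'$ as on $I_0$. Summing over the $K^{o(1)}$ ranks, and arguing in the same way for $g$, we get
$$
\norm{f_J-F}_{J'}^2+\norm{g_J-G}_{J'}^2\le K^{o(1)}\big(\cE(J')+\cE(I_0)+K^{-10}\big)\le K^{-1+5\kappa+o(1)}.
$$

Add to $\cB$ the active $I\subseteq J'$ of the block for which $\norm{f_J-F}_I^2+\norm{g_J-G}_I^2>K^{-1+7\kappa}$. The interval $J'$ is not among them. In each partition they occupy a proportion at most $K^{-2\kappa+o(1)}$ of $J'$, so their total length is at most $K^{1-\kappa+o(1)}Z$.

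Every remaining $I$ is light, so $\norm{f_I-F}_I^2+\norm{g_I-G}_I^2\le K^{-1+8\kappa}$. Proposition~\ref{P:perturb}, applied on $I$, and \eqref{E:frozen} complete the proof.
\end{proof}

\subsection{Equal leading coefficients}
Assume that $d'<d$. Let $\cR\subset\T$ be the set of rationals with denominator at most $D$, so that $|\cR|\le D^2$.

For a partition $\cQ$ of the chain we define three successive refinements $\cQ^a,\cQ^b,\cQ^c$. They are obtained by cutting each $I\in\cQ$ into dyadic intervals whose length is the least power of $2$ exceeding
$$
\Lambda^{-C_1-1}N_I^d,\qquad \Lambda N_I^{d'},\qquad \Lambda^{-1}N_I^{d'},
$$
respectively. Here $C_1$ is the constant of Lemma~\ref{L:smooth}. Consider the function
$$
V(x)=\Big(\big(f(x)e(-\alpha x)\big)_{\alpha\in\cR},\ \big(\overline{g(x)}e(-\alpha x)\big)_{\alpha\in\cR}\Big)\in\C^{2|\cR|}.
$$
Put $V^b_\cQ=\E(V|\cQ^b)$ and $V^c_\cQ=\E(V|\cQ^c)$. To a function $(v,w)$ with values in $\C^{2|\cR|}$ we \emph{associate} the pair of functions
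$$
\sum_{\alpha\in\cR}v_\alpha(x)e(\alpha x),\qquad \sum_{\beta\in\cR}\overline{w_\beta(x)}e(-\beta x).
$$

Let $f_I,g_I$ be associated with $V^c_\cQ$ on $I\in\cQ$. On an interval $S\in\cQ^c$, distinct characters $e(\alpha x)$ with $\alpha\in\cR$ have inner product $O(D^2/|S|)\le\Theta^{-1/2}$. Therefore $|V^b_\cQ|,|V^c_\cQ|\le2$ and $\norm{f_I}_S\le2$. Also $f-f_I$ has inner product $O(D^2\Theta^{-1/2})$ on $S$ with each of these characters. A test function of order $D$ is within $O(D/\Lambda)$ on $S$ of a function of period at most $D$. It follows that $f_I$ and $g_I$ are structured parts of $f$ and $g$ on $I$.

Put $\varepsilon=D^{-10}$, and define the matrix-valued function
$$
\Sigma_\cQ=\varepsilon\,\mathrm{Id}+\E\big(V^b_\cQ(V^b_\cQ)^*\,\big|\,\cQ^a\big).
$$

\begin{lemma}\label{L:matrix}
For $\cQ$ in the chain, let $\cP$ denote the first partition of its block. Then
$$
\sum_\cQ\E\norm{\Sigma_\cQ^{1/2}-\Sigma_\cP^{1/2}}_{\mathrm{HS}}^2\ll H\log D .
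$$
\end{lemma}
\begin{proof}
For a positive definite matrix $A$ let $\Phi(A)=\tr(A\log(A/\varepsilon)-A)$. We use the following form of Klein's inequality:
\begin{equation}\label{E:Klein}
\Phi(B)-\Phi(A)-\tr\big((B-A)\log(A/\varepsilon)\big)\ge\norm{B^{1/2}-A^{1/2}}_{\mathrm{HS}}^2 .
\end{equation}
To verify it, let $(x_i)$ and $(y_j)$ be orthonormal eigenbases of $A$ and $B$, with eigenvalues $a_i$ and $b_j$. The two sides are the sums, with weights $|\langle x_i,y_j\rangle|^2$, of $b_j\log(b_j/a_i)-b_j+a_i$ and of $(\sqrt{b_j}-\sqrt{a_i})^2$. The first expression is at least the second, because $\log(b/a)\ge2(1-\sqrt{a/b})$.

Let $\cP$ be any partition that precedes $\cQ$ in the chain. Then $\E(V^b_\cQ|\cP^b)=V^b_\cP$, and so $\E(\Sigma_\cQ|\cP^a)\ge\Sigma_\cP$. The matrix $\log(\Sigma_\cP/\varepsilon)$ is positive semidefinite and $\cP^a$-measurable. Hence \eqref{E:Klein} gives
$$
\E\norm{\Sigma_\cQ^{1/2}-\Sigma_\cP^{1/2}}_{\mathrm{HS}}^2\le\E\,\Phi(\Sigma_\cQ)-\E\,\Phi(\Sigma_\cP).
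$$
In particular $\E\,\Phi(\Sigma_\cQ)$ increases along the chain. It is $O(\log D)$ in absolute value, because $\tr\Sigma_\cQ\le5$. The lemma follows by summing over the blocks.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:model} when $d'<d$]
Let $I\in\cQ$ be active, and write $N=N_I$. Since $|J'|\le\Theta^{-1/2}|J|$, the function $\Sigma_\cP$ takes a constant value $\Sigma$ on $J'$. We will modify $V^b_\cQ$ on $I$ so that its covariance becomes exactly $\Sigma$.

On each interval of $\cQ^b$, let $z$ be the vector whose entries are the first $2|\cR|$ nonconstant Walsh functions of that interval, multiplied by $\sqrt\varepsilon$. Then $\tilde V=V^b_\cQ+z$ satisfies $\E(\tilde V\tilde V^*|\cQ^a)=\Sigma_\cQ$. On $I$ put
$$
V'=(v,w)=\Sigma^{1/2}\Sigma_\cQ^{-1/2}\tilde V .
$$
Then $|V'|\ll D^5$, and $V'$ is constant on dyadic intervals of length $\gg\Lambda N^{d'}/D^2$. Moreover,
\begin{equation}\label{E:cov}
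\E(V'V'^*|\cQ^a)=\Sigma,\qquad \E\big(|V'-\tilde V|^2\,\big|\,\cQ^a\big)=\norm{\Sigma_\cQ^{1/2}-\Sigma^{1/2}}_{\mathrm{HS}}^2 .
\end{equation}

Put $\cE(I)=\norm{V^c_\cQ-V'}_I^2$. The functions $(V^c_\cQ-V^b_\cQ)\mathbf 1_I$, for active $I$, are orthogonal increments of one bounded dyadic martingale. So $\sum_I|I|\,\norm{V^c_\cQ-V^b_\cQ}_I^2\ll Z$. The vector $z$ is negligible. By \eqref{E:cov} and Lemma~\ref{L:matrix}, we conclude that
$$
\sum_{I\text{ active}}|I|\,\cE(I)\le K^{2\kappa+o(1)}Z .
$$
Put $I$ into $\cB$ if $\cE(I)$ or $\cE(J')$ exceeds $K^{-1+5\kappa}$. As before, these intervals have total length at most $K^{1-\kappa+o(1)}Z$.

Let $I\notin\cB$, and let $F,G$ be associated with $V'$. The characters in $\cR$ are almost orthogonal on the intervals of $\cQ^c$, so $\norm{f_I-F}_I^2+\norm{g_I-G}_I^2\le2\cE(I)$. Thus Proposition~\ref{P:perturb} applies on $I$.

It remains to compute $A_N(F,G)$. At $x\in I^\circ$ it equals
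$$
\sum_{\alpha,\beta\in\cR}e((\alpha-\beta)x)\,\E_{n\in[N]}\,e(\alpha p(n)-\beta q(n))\,v_\alpha(x+p(n))\,\overline{w_\beta(x+q(n))}.
$$
Since $q(n)-p(n)=O(N^{d'})$, we may replace $w_\beta(x+q(n))$ by $w_\beta(x+p(n))$, with a total error $O(D^{16}/\Lambda)$ in $L^1(I)$. We then apply Lemma~\ref{L:smooth} on the cyclic group $I$ to $h=v_\alpha\overline{w_\beta}$, with the weight $e(\alpha p(n)-\beta q(n))$. This weight has period at most $D^2$; let $\gamma_{\alpha\beta}$ be its mean. By \eqref{E:cov}, we have $h^\flat=\Sigma_{\alpha\beta}+O(D^{10}/\Lambda)$, where $\Sigma_{\alpha\beta}$ is the entry of $\Sigma$ that corresponds to $v_\alpha\overline{w_\beta}$. So on $I^\circ$ the function $A_N(F,G)$ agrees with
$$
\Psi_{J'}(x)=\sum_{\alpha,\beta\in\cR}\gamma_{\alpha\beta}\,\Sigma_{\alpha\beta}\,e((\alpha-\beta)x),
$$
up to an error that is negligible in $L^1(I)$. This function depends only on $J'$. The proofs of Proposition~\ref{P:model} and of Theorem~C are complete.
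\end{proof}

\section{Applications in ergodic theory}

We now write $\mathbf A_N(x)$ for the average \eqref{E:two}.

\subsection{Functions orthogonal to the Kronecker factor}
In this subsection the system is ergodic, the polynomials satisfy \eqref{E:standing}, $|f|,|g|\le1$, and $\E(f|\cK)=0$.

\begin{lemma}\label{L:local}
For almost every $x$ we have $\E_{|m|\le2N^d}|\mathbf A_N(T^mx)|\to0$ as $N\to\infty$.
\end{lemma}
\begin{proof}
Suppose that this fails at $x$. Then there is $\delta>0$ such that, for infinitely many $N$ and some $m_0=O(N^d)$, we can apply Theorem~B or Theorem~\ref{T:Peluse} to the sequences $f(T^{m_0+m}x)$ and $g(T^{m_0+m}x)$.

If $d'=d$, then $f(T^mx)$ correlates with a linear phase on an interval of length $N^d$ at distance $O(N^d)$ from $0$, and the correlation is bounded below independently of $N$. For almost every $x$ this is excluded by the uniform Wiener--Wintner theorem \cite{B2}, applied to $T$ and $T^{-1}$. That theorem states that $\sup_\theta|\E_{m\in[M]}f(T^mx)e(\theta m)|\to0$ almost everywhere when $\E(f|\cK)=0$.

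If $d'<d$, we may assume that $k$ is fixed. We have $N'\to\infty$ and $N'=o(N^d)$. So there is $\delta'>0$ such that, for each fixed $Y\in\N$, the average of $|\E_{j\in[Y]}f(T^{m+kj}x)|$ over $m\in m_0+W_N$ is at least $\delta'-o(1)$ along our sequence of $N$. For almost every $x$, Birkhoff's theorem shows that this average tends to $\norm{\E_{j\in[Y]}f\circ T^{kj}}_{L^1(\mu)}$. As $f$ is orthogonal to the $T^k$-invariant functions, this norm is less than $\delta'$ for large $Y$. This is a contradiction.
\end{proof}

\begin{proposition}\label{P:zero}
We have $\mathbf A_N\to0$ almost everywhere.
\end{proposition}
\begin{proof}
Fix $\lambda>1$, $K\ge1$, $\eta>0$ and $N_0<N_1$, and let $\D$ be as in Theorem~C. Let $E$ be the set of $x$ such that $\E_{|m|\le2N^d}|\mathbf A_N(T^mx)|>\eta$ for some $N\ge N_0$.

Given $x\in X$, apply Theorem~C to the functions $m\mapsto f(T^mx)$ and $m\mapsto g(T^mx)$ on $[0,Z)$, identified with $\Z_Z$. Except for $O(N_1^d)$ values of $m$, their averages at $m$ equal $\mathbf A_N(T^mx)$ for all $N\in\D$. We may assume that $|I|\le2N^d$ for all pairs $(I,N)$ in the resulting cover.

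Consider such a pair, with $I$ away from the ends of $[0,Z)$. Either $T^mx\in E$ for all $m\in I$, or $\E_{m\in I}|\mathbf A_N(T^mx)|\le5\eta$. The cover has cost at most $K$, so
$$
\E_{0\le m<Z}\max_{N\in\D}|\mathbf A_N(T^mx)|\le CK^{-c}+5K\eta+\E_{0\le m<Z}\mathbf 1_E(T^mx)+O(N_1^d/Z).
$$
We integrate over $x$, and let $Z$, $N_1$ and $N_0$ tend to infinity in this order. By Lemma~\ref{L:local} we have $\mu(E)\to0$. Therefore
$$
\int\limsup_{i\to\infty}|\mathbf A_{\lfloor\lambda^i\rfloor}|\,d\mu\le CK^{-c}+5K\eta .
$$
Letting $\eta\to0$ and then $K\to\infty$, we get $\mathbf A_{\lfloor\lambda^i\rfloor}\to0$ almost everywhere. As $|f|,|g|\le1$, this implies $\limsup_N|\mathbf A_N|\le\lambda-1$ almost everywhere. Now let $\lambda\to1$ along a sequence.
\end{proof}

\subsection{Convergence and recurrence}

\begin{proof}[Proof of Theorem A]
Suppose first that $f$ and $g$ are bounded. Composing them with powers of $T$, we may assume that $p(0)=q(0)=0$. If one of $p$, $q$, $p-q$ vanishes, we apply Theorem~\ref{T:Bourgain}. If $\deg p\ne\deg q$, we apply Theorem~\ref{T:distinct}. So we may assume \eqref{E:standing}. Passing to the factor generated by $f$ and $g$, and then to ergodic components, we may also assume that the system is ergodic.

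By Proposition~\ref{P:zero}, and by its version with $(f,p)$ and $(g,q)$ exchanged, we may replace $f$ and $g$ by $\E(f|\cK)$ and $\E(g|\cK)$. If both functions are finite linear combinations of eigenfunctions, the averages converge by Weyl's equidistribution theorem. For general bounded $\cK$-measurable functions, approximate first $f$ and then $g$ in $L^2(\mu)$ by such combinations, and use the maximal inequality of Theorem~\ref{T:Bourgain}.

Finally, let $f\in L^a(\mu)$ and $g\in L^b(\mu)$, where we may assume that $a$ and $b$ are finite. Choose $a_1<a$ and $b_1<b$ with $1/a_1+1/b_1=1$. By H\"older's inequality,
$$
|\mathbf A_N(x)|\le\big(\E_{n\in[N]}|f(T^{p(n)}x)|^{a_1}\big)^{1/a_1}\big(\E_{n\in[N]}|g(T^{q(n)}x)|^{b_1}\big)^{1/b_1}.
$$
Theorem~\ref{T:Bourgain} now gives $\norm{\sup_N|\mathbf A_N|}_{L^1(\mu)}\ll_{a,b}\norm f_{L^a(\mu)}\norm g_{L^b(\mu)}$. The result follows by approximating $f$ and $g$ by bounded functions.
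\end{proof}

\begin{proof}[Proof of the Corollary]
In $(i)$, both limits exist almost everywhere by Theorem~A. They agree as $L^2$ limits by \cite[Theorem A]{Fr}.

In $(ii)$, the density exists almost everywhere by Theorem~A. Suppose that it vanishes on a set $B\subset A$ of positive measure. Integrating over $B$ gives
$$
\lim_{N\to\infty}\E_{n\in[N]}\,\mu(B\cap T^{-p(n)}B\cap T^{-q(n)}B)=0 .
$$
But this limit is positive whenever $\mu(B)>0$ and $p,q$ have a common root modulo every positive integer, by \cite[Section 5.3]{Fr} or \cite{BLL}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} D.~Altman, M.~Sawhney. On polynomial progressions via transference. Preprint, 2025.

\bibitem{BL} V.~Bergelson, A.~Leibman. A nilpotent Roth theorem. \emph{Invent. Math.} {\bf 147} (2002), 429--470.

\bibitem{BLL} V.~Bergelson, A.~Leibman, E.~Lesigne. Intersective polynomials and the polynomial Szemer\'edi theorem. \emph{Adv. Math.} {\bf 219} (2008), 369--388.

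\bibitem{B1} J.~Bourgain. Pointwise ergodic theorems for arithmetic sets. \emph{Publ. Math. IH\'ES} {\bf 69} (1989), 5--45.

\bibitem{B2} J.~Bourgain. Double recurrence and almost sure convergence. \emph{J. Reine Angew. Math.} {\bf 404} (1990), 140--161.

\bibitem{De} C.~Demeter. Pointwise convergence of the ergodic bilinear Hilbert transform. \emph{Illinois J. Math.} {\bf 51} (2007), 1123--1158.

\bibitem{DL} J.-M.~Derrien, E.~Lesigne. Un th\'eor\`eme ergodique polynomial ponctuel pour les endomorphismes exacts et les $K$-syst\`emes. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 32} (1996), 765--778.

\bibitem{Fr} N.~Frantzikinakis. Multiple ergodic averages for three polynomials and applications. \emph{Trans. Amer. Math. Soc.} {\bf 360} (2008), 5435--5475.

\bibitem{GT} B.~Green, T.~Tao. The quantitative behaviour of polynomial orbits on nilmanifolds. \emph{Ann. of Math.} {\bf 175} (2012), 465--540.

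\bibitem{HKLMY} R.~Han, V.~Kova\v c, M.~Lacey, J.~Madrid, F.~Yang. Improving estimates for discrete polynomial averages. \emph{J. Fourier Anal. Appl.} {\bf 26} (2020).

\bibitem{HK} B.~Host, B.~Kra. Convergence of polynomial ergodic averages. \emph{Israel J. Math.} {\bf 149} (2005), 1--19.

\bibitem{KMPWW} D.~Kosz, M.~Mirek, S.~Peluse, R.~Wan, J.~Wright. The multilinear circle method and a question of Bergelson. arXiv:2411.09478.

\bibitem{KMT} B.~Krause, M.~Mirek, T.~Tao. Pointwise ergodic theorems for non-conventional bilinear polynomial averages. \emph{Ann. of Math.} {\bf 195} (2022), 997--1109.

\bibitem{KKL} N.~Kravitz, B.~Kuca, J.~Leng. Quantitative concatenation for polynomial box norms. arXiv:2407.08636.

\bibitem{Lb} A.~Leibman. Convergence of multiple ergodic averages along polynomials of several variables. \emph{Israel J. Math.} {\bf 146} (2005), 303--315.

\bibitem{Le} J.~Leng. Efficient equidistribution of nilsequences. arXiv:2312.10772.

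\bibitem{LSS} J.~Leng, A.~Sah, M.~Sawhney. Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm. arXiv:2402.17995.

\bibitem{Mi} M.~Mirek. The circle method and pointwise ergodic theorems. arXiv:2602.11344.

\bibitem{O} OpenAI. Pointwise multiple ergodic averages for mixing transformations. Preprint, 2026, github.com/openai/math.

\bibitem{Pe} S.~Peluse. Bounds for sets without polynomial progressions. \emph{Forum Math. Pi} {\bf 8} (2020), e16.

\bibitem{PSS} S.~Peluse, A.~Sah, M.~Sawhney. Effective bounds for Roth's theorem with shifted square common difference. arXiv:2309.08359.

\end{thebibliography}

\end{document}
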